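# Serre's conjecture on Artin characters in mixed characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group act on a regular local ring with an isolated fixed point. In 1960 Serre conjectured that the lengths of the fixed-point schemes define the character of a representation, rational over $\mathbf Q_\ell$. We prove the conjecture in every dimension and characteristic. The new case is mixed characteristic, where the known results were limited to dimension at most two. The proof writes a fixed-point multiplicity as an $\ell$-adic linking number and computes that number from the wild ramification of the vanishing cycles.

## 1. Introduction

Let $(A,\mathfrak m)$ be a regular local ring of residue characteristic $p\ge 0$, and let $G$ be a finite group of automorphisms of $A$. For an automorphism $\sigma$, let $I_\sigma$ be the ideal generated by all $\sigma(a)-a$, and put $i(\sigma)=\operatorname{length}(A/I_\sigma)$. Assume:

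**(H)** The map $A^G\to A/\mathfrak m$ is surjective, and $i(\sigma)<\infty$ for all $\sigma\in G\setminus\{1\}$.

Define
$$a_G(\sigma)=-i(\sigma)\quad(\sigma\ne1),\qquad a_G(1)=\sum_{\sigma\ne1}i(\sigma),\qquad \mathrm{sw}_G=a_G-r_G+1,$$
where $r_G$ is the regular character. Serre [Se1, §6] conjectured that $a_G$ is the character of a representation, and that this representation is rational over $\mathbf Q_\ell$ for every prime $\ell\neq p$. He also assumed that $A^G$ is noetherian and that $A$ is finite over it. We do not need this.

### Previous results

* In dimension 1 the conjecture is the theorem of Artin, with rationality due to Serre. By Swan, $\mathrm{sw}_G$ is then the character of a projective $\mathbf Z_\ell[G]$-module. See [Se2, §19].
* In dimension 2, Kato–Saito–Saito [KSS] treated equal characteristic, and Abbes [Abb] treated mixed characteristic under extra hypotheses. Kato–Saito [KS] proved that $a_G$ is a character for all $A$ of dimension 2.
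* Abe [Abe] proved the conjecture in equal characteristic in all dimensions, by proving the fixed-point formula of [KSS, Conjecture 5.1]. His proof uses Artin–Schreier sheaves.

To my knowledge, the mixed characteristic case was open in every dimension $\geq 3$.

### New results

**Theorem A.** *Assume* (H), *and let $\ell\ne p$ be a prime. Then $a_G$ is the character of a $\mathbf Q_\ell[G]$-module. More precisely, $\mathrm{sw}_G$ is the character of a finitely generated projective $\mathbf Z_\ell[G]$-module.*

Theorem A follows from the next two results. In both, $O$ is a complete discrete valuation ring, of any characteristic, with algebraically closed residue field $k$, and $S=\operatorname{Spec}O$.

**Theorem B.** *Let $\mathcal X$ be a regular flat $S$-scheme of finite type and relative dimension $d\ge1$, smooth outside a closed point $x$ of the special fibre. Let $X$ be its strict localization at $x$, and let $\Phi=(R^d\Phi\,\mathbf Q_\ell)_x$ be the space of vanishing cycles, with $\ell$ invertible in $O$. If $\sigma$ is an $S$-automorphism of $X$ with $i(\sigma)<\infty$, then*
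$$i(\sigma)=(-1)^{d+1}\operatorname{Tr}(\sigma^*\mid \operatorname{dt}\Phi).$$

Here $\operatorname{dt}$ is the total dimension representation, recalled in §2.2.

**Theorem C.** *Let $A$ be a complete regular local ring of dimension $d+1$, flat and local over $O$, with residue field $k$. Let $G$ act $O$-linearly and satisfy* (H). *For every $N$ there is an affine regular flat $S$-scheme $\mathcal X$ of finite type and relative dimension $d$, with a $G$-action and a fixed closed point $x$, such that:*

* *$\mathcal X\setminus\{x\}$ is smooth over $S$;*
* *$\mathcal O_{\mathcal X,x}/\mathfrak m_x^N\cong A/\mathfrak m^N$ equivariantly.*

Theorem B extends Abe's formula to mixed characteristic. Its counterpart for $\sigma=1$ is the Deligne–Milnor formula, proved by Beraldo and Pippi [BP] using non-commutative geometry. They remark that their method extends to endomorphisms, and leave the formulation to the reader. Our proof of Theorem B is independent of [BP].

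A formula for isolated singularities does not by itself give Serre's conjecture. The ring $A$ is not assumed to be algebraizable, and (H) does not require the singularities of $A/pA$ to be isolated. Theorem C removes both obstacles.

### Method

One step of the proof resembles the mechanism of Yatagawa's paper [Y], which builds on Deligne–Illusie [Il1], Vidal [Vi] and Saito–Yatagawa [SY]. To show that an invariant depends only on wild ramification, one passes to a Galois cover. There one writes the invariant as an average of traces against integer weights, which are independent of the coefficients and vanish outside wild inertia.

In [Y] the invariant is a direct image. In §3 we obtain a similar formula for a *linking class* $c_V\in H^1(K,\operatorname{End}V)$ attached to a Galois representation $V$ of $K=\operatorname{Frac}O$. The weights turn out to be the Swan character plus the regular character. The main theorem of [Y] is not used.

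In §4 a pencil of regular schemes shows that $c_V$ computes linking on every regular hypersurface. In §5 we express $i(\sigma)$ as a linking number. The topological model is the Seifert form of the link of a singularity. Theorem C is proved in §6 and Theorem A in §7.

## 2. Conventions and quoted results

Let $s$ and $\eta$ be the closed and generic points of $S$. Let $\varpi$ be a uniformizer, $I$ the absolute Galois group of $K$, and $\Lambda=\mathbf Q_\ell$. We fix a generator of $\mathbf Z_\ell(1)$ and omit Tate twists. Cohomology is $\ell$-adic, with coefficients $\Lambda$ unless indicated. With finite coefficients, all the groups that occur are finite by [SGA4½, Th. finitude], so the quoted theorems pass to the limit.

A sheaf on $S$ or $\eta$ and its pull-backs are denoted by the same letter. For any $S$-scheme $U$, the letter $j$ denotes the inclusion $U_\eta\to U$. If $U$ is essentially smooth over $S$ and $V$ is a representation of $I$, then $Rj_*V$ on $U$ is pulled back from $S$, by smooth base change. A class with coefficients $j_!F$ can be multiplied by a class defined only on $U_\eta$, because $j_!F\otimes Rj_*F'=j_!(F\otimes F')$.

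We write $(f)\in H^1$ for the Kummer class of a unit $f$. We identify $H^1(\eta)$ with $\Lambda$ by $(f)\mapsto v_K(f)$, and do likewise for finite separable extensions $L$. Corestriction is then the identity of $\Lambda$, since $v_K\circ N_{L/K}=v_L$. The group $I$ has $\ell$-cohomological dimension 1.

The symbol $\doteq$ means equality up to a sign depending only on $d$. The resulting sign is determined at the end of §5.

### 2.1. Purity, cycle classes and vanishing cycles

We use Gabber's absolute purity theorem, the transitivity of Gysin maps, and their agreement with trace maps for flat local complete intersection morphisms [Ri]. Let $D$ be strictly local and regular of dimension $n\ge1$, with closed point $z$. Then:

**(P1)** $H^q(D\setminus z)=0$ for $q\ne0,2n-1$. The class of $z$ gives an isomorphism $\int:H^{2n-1}(D\setminus z)\cong H^{2n}_z(D)\cong\Lambda$.

**(P2)** If $y$ is a regular parameter, then $H^*(D\setminus\{y=0\})$ has basis $1,(y)$.

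**(P3)** For a system of parameters $f_1,\dots,f_n$, the product of the classes of the divisors $f_i=0$ in $H^{2n}_z(D)$ equals $\operatorname{length}(\mathcal O_D/(f_1,\dots,f_n))\cdot\mathrm{cl}(z)$.

Statement (P3) is the usual compatibility of cycle classes with proper intersections. It follows by applying the Chern character with supports [Gi] to the Koszul complex, whose class in $K$-theory with support in $z$ is the length times the class of the residue field.

In the situation of Theorem B we also use:

**(V1)** The geometric generic fibre of $X$ has cohomology $\Lambda$ in degree $0$, $\Phi$ in degree $d$, and $0$ in other degrees [Il2].

**(V2)** $\Phi$ is *quasi-unipotent*: an open subgroup of $I$ acts unipotently on it.

For (V2), take an alteration that is semistable over a finite extension of $S$ [dJ]. The nearby cycle complex of $\mathcal X$ is a direct summand of the direct image of that of the alteration. An open subgroup of $I$ acts trivially on the nearby cycle sheaves of the alteration [RZ].

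### 2.2. Total dimension

Let $V$ be a quasi-unipotent $\Lambda$-representation of $I$. Choose a finite Galois extension $L/K$, with group $\Gamma$ of order $e\ge2$, whose absolute Galois group $I_L$ acts unipotently on $V$. Let $\pi$ be a uniformizer of $L$. The classical Swan character is
$$\mathrm{sw}_\Gamma(\gamma)=-v_L(1-\gamma\pi/\pi)\quad(\gamma\ne1),\qquad \sum_\gamma \mathrm{sw}_\Gamma(\gamma)=0.$$
It is invariant under $\gamma\mapsto\gamma^{-1}$, and it is the character of a $\Lambda[\Gamma]$-module $\mathrm{Sw}_\Gamma$ [Se2, §19].

Filter $V$ by the kernels of the powers of the augmentation ideal of $I_L$. This filtration is stable under $I$ and under $\operatorname{End}_I(V)$, and $\Gamma$ acts on $\operatorname{gr}V$. Put
$$\operatorname{dt}V=V\oplus(\mathrm{Sw}_\Gamma\otimes\operatorname{gr}V)^\Gamma .$$
Every $u\in\operatorname{End}_I(V)$ acts on this space, and
$$\operatorname{Tr}(u\mid\operatorname{dt}V)=\operatorname{Tr}(u\mid V)+\frac1e\sum_{\gamma\in\Gamma}\mathrm{sw}_\Gamma(\gamma)\operatorname{Tr}(\gamma u\mid\operatorname{gr}V).\tag{1}$$
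This number is independent of $L$. It is unchanged when $(V,u)$ is replaced by the dual representation and the transpose of $u$.

### 2.3. Residues and linking operators

Let $U$ be regular, let $Z=\{h=0\}$ be a regular divisor, and let $F$ be a complex on $U$. Purity identifies $H^{q+2}_Z(U,F)$ with $H^q(Z,F)$ in each of two cases:

* $F$ is lisse near $Z$;
* $(U,Z)$ is an essentially smooth pair over $S$, and $F$ is pulled back from $S$.

In these cases there is an exact sequence
$$H^{q+1}(U,F)\to H^{q+1}(U\setminus Z,F)\xrightarrow{\ \partial\ }H^q(Z,F)\to H^{q+2}(U,F).\tag{2}$$
We normalize $\partial$ so that $\partial((h))=1$ and $\partial(\alpha\cup\beta)=\partial\alpha\cup\beta|_Z$ for classes $\beta$ defined on $U$. Put
$$\mathrm{sp}_h(\alpha)=\partial\big((h)\cup\alpha\big).$$
For classes $\beta$ defined on $U$ we then have
$$\mathrm{sp}_h(\beta)=\beta|_Z,\qquad \mathrm{sp}_h((h))=0,\qquad \mathrm{sp}_h(\alpha\cup\beta)=\mathrm{sp}_h(\alpha)\cup\beta|_Z.\tag{3}$$
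Both $\partial$ and $\mathrm{sp}_h$ are natural in $F$. They commute with pull-back between two such situations, where the second divisor is defined by the pull-back of $h$. Multiplying $h$ by a unit of $O$ does not change $(h)$.

If $H^{d+1}(U,F)=H^{d+2}(U,F)=0$, the *linking operator* of $(U,h,F)$ is
$$\mathrm{sp}_h\circ\partial^{-1}:H^d(Z,F)\to H^{d+1}(Z,F).$$

## 3. The linking class of a Galois representation

Keep the notation of §2.2. Put $S'=\operatorname{Spec}O_L$ and $\eta'=\operatorname{Spec}L$. Let
$$E(y)=\prod_{\gamma\in\Gamma}(y-\gamma\pi)\in O[y]$$
be the Eisenstein polynomial of $\pi$. Let $T$ be the strict localization of $\mathbf A^1_S$ at the origin of the special fibre, and put $T^*=T\setminus\{y=0\}$. We identify the divisor $E=0$ in $T^*$ with $\eta'$ by $y=\pi$.

The unipotent action of $I_L$ on $V$ factors through $\mathbf Z_\ell(1)$. The tower of $\ell$-power roots of $y$ therefore defines a filtered lisse sheaf $\tilde V$ on $\mathbf G_{m,S}$, with an identification $\tilde V|_{\eta'}=V|_{\eta'}$. The sheaf $\operatorname{gr}\tilde V$ is constant.

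Let $\mathcal F\subset\mathcal Hom(V,\tilde V)$ be the sheaf on $T^*_\eta$ of homomorphisms that preserve the filtrations.

**Lemma 1.** *We have $R\Gamma(T^*_{S'},j_!\Lambda)=0$ and $R\Gamma(T^*,j_!\mathcal F)=0$.*

*Proof.* By (P2), the cohomology of $T^*_{S'}$ and that of its closed fibre both have basis $1,(y)$. So restriction is an isomorphism, which proves the first assertion.

The sheaf $\mathcal F$ is an iterated extension of sheaves $\mathcal Hom(\operatorname{gr}_aV,\operatorname{gr}_b\tilde V)$. These are pulled back from representations of $\Gamma$. Such a representation is a direct summand of a multiple of the regular representation. For the regular representation, the required vanishing is the first assertion. ∎

By Lemma 1 and (2), there is a unique class
$$\mathcal G\in H^1(T^*\setminus\eta',j_!\mathcal F)\quad\text{with}\quad\partial\mathcal G=\mathrm{id}\in H^0(\eta',\mathcal F).$$
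Let $c'\in H^1(\eta',\operatorname{End}V)$ be the image of $\mathrm{sp}_E(\mathcal G)$. Define the *linking class*
$$c_V=e^{-1}\operatorname{cores}_{L/K}(c')\in H^1(\eta,\operatorname{End}V).$$

**Proposition 2.** *For $u\in\operatorname{End}_I(V)$, we have $\operatorname{Tr}(c_V\circ u)=-\operatorname{Tr}(u\mid\operatorname{dt}V)$ in $H^1(\eta)=\Lambda$.*

*Proof.* Pull back to $T^*_{S'}$. The divisor $\eta'$ splits into the points $\eta'_\gamma=\{y=\gamma\pi\}$. On the generic fibre, both $\operatorname{gr}V$ and $\operatorname{gr}\tilde V$ are now the constant sheaf with fibre $\operatorname{gr}V$. Hence
$$\tau(\varphi)=\operatorname{Tr}(\operatorname{gr}\varphi\circ \operatorname{gr}u)$$
defines a morphism $\tau:\mathcal F\to\Lambda$.

On $\eta'_\gamma$ the two trivializations differ by $\gamma^{\pm1}$. The residue of $\tau\mathcal G$ there is thus
$$n_\gamma=\operatorname{Tr}(\gamma^{\pm1}u\mid\operatorname{gr}V).$$
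The exponent is a matter of convention and does not affect what follows.

The function $1-\gamma\pi/y$ has divisor $\eta'_\gamma$ on $T^*_{S'}$, and it equals $1$ on the closed fibre. Its Kummer class therefore lifts to a class with coefficients $j_!\Lambda$. By Lemma 1, such classes are determined by their residues. So the image of $\tau\mathcal G$ in cohomology with coefficients $\Lambda$ is
$$\sum_\gamma n_\gamma\cdot(1-\gamma\pi/y).$$

Apply $\mathrm{sp}_E$ at $\eta'_1$, using (3). For $\gamma\ne1$, the Kummer class contributes $v_L(1-\gamma\pi/\pi)=-\mathrm{sw}_\Gamma(\gamma)$. For $\gamma=1$, write
$$1-\frac{\pi}{y}=\frac{E(y)}{y\prod_{\gamma\ne1}(y-\gamma\pi)}.$$
This class contributes $-v_L\big(\pi\prod_{\gamma\neq1}(\pi-\gamma\pi)\big)=-e-\mathrm{sw}_\Gamma(1)$.

On $\eta'_1$, the map $\tau$ is $\varphi\mapsto\operatorname{Tr}(\varphi u)$. Hence
$$\operatorname{Tr}(c'\circ u)=-e\,n_1-\sum_\gamma\mathrm{sw}_\Gamma(\gamma)\,n_\gamma .$$
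Now corestrict, divide by $e$, and compare with (1). ∎

## 4. Linking on a regular hypersurface

In §§4–5 we are in the situation of Theorem B. The point $x$ is not a smooth point. Otherwise $I_\sigma$ would be generated by $d$ elements in a local ring of dimension $d+1$.

Since $\mathcal X$ is regular, its special fibre has embedding dimension $d+1$ at $x$. After shrinking, we may write $\mathcal X=\{g=0\}$ in a smooth affine $S$-scheme $\mathcal P$ of relative dimension $d+1$. Let $P$ be the strict localization of $\mathcal P$ at $x$.

Regularity gives $g\notin\mathfrak m_P^2$, and non-smoothness gives $g\in(\varpi)+\mathfrak m_P^2$. So $g$ is congruent modulo $\mathfrak m_P^2$ to a uniformizer of $O$.

By smooth base change, $H^q(P_\eta,V)=H^q(I,V)=0$ for $q\ge2$. Since $d\geq 1$, the triple $(P_\eta,g,V)$ has a linking operator
$$\kappa:H^d(X_\eta,V)\to H^{d+1}(X_\eta,V).$$

**Proposition 3.** *If $V$ is quasi-unipotent, then $\kappa(a)=c_V\cup a$ for all $a\in H^d(X_\eta,V)$.*

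*Proof.* We embed $X_L=X\times_S\eta'$ as a divisor in two ways.

* It is the divisor $g=0$ in $U_0=P_L$. Let $\kappa_0$ be the linking operator of $(U_0,g,V)$.
* Let $U_1$ be the complement of $y=0$ in the strict localization of $\mathcal X\times\mathbf A^1$ at $(x,0)$. Then $X_L$ is the divisor $E=0$ in $U_1$. By (P2) and unipotence, $H^q(U_1,\tilde V)=0$ for $q\ge2$. Let $\kappa_1$ be the linking operator of $(U_1,E,\tilde V)$.

*Step 1: $\kappa_0=\kappa_1$.* Multiply $g$ by a unit of $O$ so that $g\equiv E(0)\bmod\mathfrak m_P^2$. Since $e\ge2$, we also have $E\equiv E(0)\bmod(\varpi,y)^2$. Put $h=g-E$, and consider the pencil
$$\mathcal D=\{tg+(1-t)E=0\}\subset\mathcal P\times\mathbf A^1_y\times\mathbf A^1_t .$$
It contains the line $C=\{x\}\times\{0\}\times\mathbf A^1_k$.

At every closed point of $C$, the equation of $\mathcal D$ is congruent to the uniformizer $E(0)$ modulo the square of the maximal ideal. Hence $\mathcal D$ is regular there, and $y$ is a regular parameter. Replace $\mathcal D$ by an open neighbourhood of $C$ on which $\mathcal D$ and its divisor $y=0$ are regular.

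Put $\mathcal U=\mathcal D\setminus\{y=0\}$. The divisor $h=0$ in $\mathcal D$ is an open subscheme of $\mathcal X_{S'}\times\mathbf A^1_t$. Its intersection $\mathcal Z$ with $\mathcal U$ is its generic fibre, which is regular. On $\mathcal Z$, the sheaf $\tilde V$ is the pull-back of $V|_{\eta'}$.

For $\mathcal W=\mathcal U$, $\mathcal Z$ or $\mathcal U\setminus\mathcal Z$, with inclusion $w:\mathcal W\to\mathcal D$, put
$$\mathcal H^q(\mathcal W)=(R^qw_*\tilde V)|_C.$$
By (P2) and unipotence, $\mathcal H^q(\mathcal U)=0$ for $q\ge2$. Sheafifying §2.3 therefore gives
$$\mathcal H^d(\mathcal Z)\xleftarrow[\ \sim\ ]{\partial}\mathcal H^{d+1}(\mathcal U\setminus\mathcal Z)\xrightarrow{\mathrm{sp}_h}\mathcal H^{d+1}(\mathcal Z).$$
By smooth base change for $\mathcal X_{S'}\times\mathbf A^1_t\to\mathcal X_{S'}$, the sheaf $\mathcal H^q(\mathcal Z)$ is constant with value $H^q(X_L,V)$. So $\mathrm{sp}_h\partial^{-1}$ is a morphism of constant sheaves on the connected scheme $C$. Its stalks at $t=0$ and $t=1$ are therefore equal.

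After strict localization, the slice $t=0$ of $(\mathcal U,h,\tilde V)$ is $(U_0,g,V)$, and the slice $t=1$ is $(U_1,-E,\tilde V)$. Restriction to a slice commutes with $\partial$ and $\mathrm{sp}_h$, and it induces the identity on $H^q(X_L,V)$. So the two stalks are $\kappa_0$ and $\kappa_1$.

*Step 2: computation of $\kappa_1$.* Pull $\mathcal G$ back along $U_1\to T^*$, and pull $a$ back along $(U_1)_\eta\to X_\eta$. Their product lies in $H^{d+1}(U_1\setminus X_L,j_!\tilde V)$. Let $\alpha$ be its image with coefficients $\tilde V$. By §2.3,
$$\partial\alpha=a|_{X_L},\qquad \mathrm{sp}_E(\alpha)=c'\cup a|_{X_L}.$$
Therefore
$$\kappa(a)|_{X_L}=\kappa_0(a|_{X_L})=\kappa_1(a|_{X_L})=c'\cup a|_{X_L}.$$
Corestriction to $X_\eta$ gives $e\,\kappa(a)=e\,c_V\cup a$. ∎

## 5. Proof of Theorem B

From now on take $V=\Phi^\vee$, which is quasi-unipotent by (V2). By (V1) and the Hochschild–Serre spectral sequence, there are a surjection and an isomorphism
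$$H^d(X_\eta,V)\twoheadrightarrow(\Phi\otimes V)^I=\operatorname{End}_I(\Phi),\qquad H^{d+1}(X_\eta,V)\cong H^1(\eta,\Phi\otimes V).$$
Fix $a\in H^d(X_\eta,V)$ mapping to the identity. Evaluation $\Phi\otimes V\to\Lambda$ gives a map
$$\operatorname{Tr}:H^{d+1}(X_\eta,V)\to H^1(\eta)=\Lambda.$$

Put $X^\circ=X\setminus x$ and $P^\circ=P\setminus x$. Let $Y\subset D$ be the strict localizations at $(x,x)$ of $\mathcal X\times_S\mathcal X\subset\mathcal P\times_S\mathcal X$, with projections $p_1,p_2$. The scheme $D$ is regular of dimension $2d+2$, and $Y$ is the divisor $p_1^*g=0$. Put
$$D'=p_1^{-1}(P^\circ)\cap p_2^{-1}(X^\circ),\qquad Y'=Y\cap D'.$$
Then $(P^\circ,X^\circ)$ and $(D',Y')$ are essentially smooth pairs over $S$. Let $\Delta\subset Y$ be the diagonal, and let $\delta:X^\circ\to Y'$ be the diagonal map.

We identify $H^*(X_\eta,V)$ with $H^*(X^\circ,Rj_*V)$. The products below use the evaluation map $\mathrm{ev}:Rj_*V\otimes j_!\Phi\to\Lambda$.

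### 5.1. Decomposing the diagonal

**Lemma 4.** *There is a class $b\in H^d(X^\circ,j_!\Phi)$ such that:*

1. *$\mathrm{cl}(\Delta)\doteq p_1^*a\cup p_2^*b$ in $H^{2d}(Y')$;*
2. *$\int c\cup b\doteq\operatorname{Tr}(c)$ for all $c\in H^{d+1}(X_\eta,V)$.*

*Proof.* Let $\mathcal N$ be the derived direct image of $\Lambda$ under $X\to S$. By (V1), its cohomology sheaves are $\Lambda$ in degree $0$ and $j_!\Phi$ in degree $d$. The class $a$ is a morphism $j_!\Phi[-d]\to\mathcal N$ inducing the identity in degree $d$. It gives a splitting
$$\mathcal N=\Lambda\oplus j_!\Phi[-d].$$

Put $\mathcal X^\circ=\mathcal X\setminus x$. Let $\bar f:\mathcal X\to S$ and $f:\mathcal X^\circ\to S$ be the structure maps. For a complex $F$ on $S$, Poincaré duality gives
$$H^{2d}(\mathcal X^\circ,F)=\operatorname{Hom}(Rf_!\Lambda,F),$$
where a class acts by cup product followed by the trace map $\operatorname{Tr}_f$.

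For $F=R\bar f_*\Lambda$, the left side is $H^{2d}(\mathcal X\times_S\mathcal X^\circ)$, by smooth base change. The diagonal acts as the identity correspondence, so its class corresponds to the natural map $Rf_!\Lambda\to R\bar f_*\Lambda$.

Let $r:Rf_!\Lambda\to\mathcal N$ be the composite of this map with restriction to $X$. Let $\rho:Rf_!\Lambda\to j_!\Phi[-d]$ be its second component. Under duality, $r$ corresponds to a pair
$$(b_0,\bar b)\in H^{2d}(\mathcal X^\circ)\oplus H^d(\mathcal X^\circ,j_!\Phi).$$
The diagonal class on $X\times_S\mathcal X^\circ$ is then $p_2^*b_0\pm p_1^*a\cup p_2^*\bar b$. Put $b=\bar b|_{X^\circ}$. Since $H^{2d}(X^\circ)=0$ by (P1), assertion 1 follows.

For assertion 2, let $\iota:\mathcal X^\circ\to\mathcal X$ be the inclusion. For a complex $F$ on $\mathcal X^\circ$ there is a map, natural in $F$,
$$\theta:H^q(X^\circ,F)\cong H^{q+1}_x(\mathcal X,\iota_!F)\longrightarrow H^{q+1}_s(S,Rf_!F).$$
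By transitivity of Gysin maps for $x\to\mathcal X\to S$, the trace map sends $\mathrm{cl}(x)$ to $\mathrm{cl}(s)$. So $\operatorname{Tr}_f\circ\theta\doteq\int$ as maps $H^{2d+1}(X^\circ)\to H^2_s(S)=\Lambda$. Naturality of $\theta$ for multiplication by $\bar b$ now gives
$$\int c\cup b\doteq \mathrm{ev}\big(\rho\,\theta(c)\big),\qquad\text{where }\theta(c)\in H^{d+2}_s(S,Rf_!\Lambda\otimes Rj_*V).$$

Let $F$ be the pull-back of $Rj_*V$ from $S$ to $X$. Its derived direct image on $S$ is $\mathcal N\otimes Rj_*V$, as one checks on the two stalks. Thus
$$r\theta(c)\in H^{d+2}_s(S,\mathcal N\otimes Rj_*V)=H^{d+2}_{X_s}(X,F).$$
This class is obtained from the boundary of $c$ in $H^{d+2}_x(X,F)$ by enlarging the support. It is therefore the boundary of
$$c\in H^{d+1}(X_\eta,V)=H^{d+1}(\eta,\mathcal N\otimes V).$$
Project $\mathcal N$ to $j_!\Phi[-d]$ and evaluate. We find that $\mathrm{ev}(\rho\theta(c))$ is, up to sign, the boundary in $H^2_s(S)$ of $\operatorname{Tr}(c)\in H^1(\eta)$. The boundary of $(\varpi)$ is $\pm\mathrm{cl}(s)$, so assertion 2 follows. ∎

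### 5.2. The multiplicity as a linking number

**Proposition 5.** *We have $i(\sigma)\doteq\int\kappa(\sigma^*a)\cup b$.*

*Proof.* Put $\Delta_\sigma=(\sigma\times1)^{-1}(\Delta)\subset Y$. It is regular of codimension $d+1$ in $D$. It meets $\Delta\cong X$ in the subscheme defined by $I_\sigma$.

The class of $\Delta_\sigma$ in $H^{2d+2}_{\Delta_\sigma}(D)$ is the boundary of a unique $\omega\in H^{2d+1}(D\setminus\Delta_\sigma)$. By (P3),
$$\int\delta^*\omega\doteq i(\sigma).\tag{4}$$
Let $\omega'$ be the restriction of $\omega$ to $D'\setminus Y'$. Transitivity of Gysin maps gives $\partial\omega'\doteq\mathrm{cl}(\Delta_\sigma)$ in $H^{2d}(Y')$. Since $\omega$ is defined on a neighbourhood of $\delta(X^\circ)$, formula (3) gives
$$\delta^*\mathrm{sp}_g(\omega')=\delta^*\omega.\tag{5}$$

Let $\alpha\in H^{d+1}(P_\eta\setminus X_\eta,V)=H^{d+1}(P\setminus X,Rj_*V)$ be the class with $\partial\alpha=\sigma^*a$. Put
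$$\beta=p_1^*\alpha\cup p_2^*b\in H^{2d+1}(D'\setminus Y').$$
By §2.3,
$$\partial\beta=p_1^*\sigma^*a\cup p_2^*b,\qquad \delta^*\mathrm{sp}_g(\beta)=\kappa(\sigma^*a)\cup b.\tag{6}$$
Pulling back assertion 1 of Lemma 4 by $\sigma\times1$ gives $\partial\omega'=\varepsilon\,\partial\beta$, with a sign $\varepsilon$ depending only on $d$. By (2), the class $\omega'-\varepsilon\beta$ is the restriction of some $\zeta\in H^{2d+1}(D')$. In view of (4)–(6), it remains to prove that $\zeta=0$.

The complement $\Theta=D\setminus D'$ has two parts:

* $p_2^{-1}(x)\cong P_s$, which is regular and irreducible of codimension $d+1$;
* $p_1^{-1}(x)\cong X_s$, which has codimension $d+2$.

By purity and stratification, cohomology with support in the second part vanishes in degrees below $2d+4$. Hence $H^{2d+1}(D')=H^{2d+2}_\Theta(D)$ is spanned by the class of the first part.

Let $\xi$ be the generic point of the first part. Let $D_{(\xi)}$ be the strict localization there, and $D_{(\xi)}^\circ$ its punctured spectrum. By the preceding paragraph, it suffices to show that $\zeta$ vanishes on $D^\circ_{(\xi)}$.

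Since $X$ is flat over $S$, we have $\xi\notin Y$. So $D^\circ_{(\xi)}$ maps to $D'\setminus Y'$, and $\zeta$ restricts there to $\omega'-\varepsilon\beta$.

The class $\omega$ is defined on all of $D_{(\xi)}$, so it vanishes there. The class $p_1^*\alpha$ is also defined on all of $D_{(\xi)}$, with coefficients pulled back from $S$. There it lies in
$$(R^{d+1}j_*V)_s=H^{d+1}(I,V)=0.$$
Thus both $\omega'$ and $\beta$ vanish on $D^\circ_{(\xi)}$, and $\zeta=0$. ∎

### 5.3. Conclusion

Let $u\in\operatorname{End}_I(V)$ be the transpose of $\sigma^*$. Apply Proposition 5, Lemma 4, Proposition 3 and Proposition 2, in that order:
$$i(\sigma)\doteq\operatorname{Tr}\kappa(\sigma^*a)=\operatorname{Tr}(c_V\cup\sigma^*a)\doteq\operatorname{Tr}(c_V\circ u)=-\operatorname{Tr}(\sigma^*\mid\operatorname{dt}\Phi).$$

All the signs come from conventions for boundary maps, shifts and products. So the total sign depends only on $d$, and one example determines it.

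Take $O=\mathbf C[[\varpi]]$, the quadric $x_0^2+\dots+x_d^2=\varpi$, and $\sigma=-1$. Then $i(\sigma)=1$. The space $\operatorname{dt}\Phi=\Phi$ is the top cohomology of the $d$-sphere, on which the antipodal map acts by $(-1)^{d+1}$. This proves Theorem B. ∎

## 6. Proof of Theorem C

We first algebraize $A$. We then shrink the non-smooth locus repeatedly by small equivariant perturbations.

Enlarge $N$ so that $N\ge2$ and $\mathfrak m^{N-1}\subset I_\sigma$ for all $\sigma\ne1$. We use the following observation.

**(∗)** *Let $(A',\mathfrak m')$ be a noetherian local ring of dimension $d+1$ with a $G$-action, such that $A'/\mathfrak m'^N\cong A/\mathfrak m^N$ equivariantly. Then $A'$ is regular and has the same numbers $i(\sigma)$, for $\sigma\neq1$, as $A$.*

Indeed, the embedding dimensions agree, and Nakayama's lemma gives $\mathfrak m'^{N-1}\subset I'_\sigma$.

### Step 1. Models

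Choose $t_1,\dots,t_d\in A^G$ such that $\varpi,t_1,\dots,t_d$ is a system of parameters. To do so, take for $t_i$ the norm of an element of $\mathfrak m$ that avoids the minimal primes of the $G$-stable ideal $(\varpi,t_1,\dots,t_{i-1})$. Then $A$ is finite over $O[[t]]$. It is free because it is Cohen–Macaulay.

A *model* consists of:

* a domain $R$, étale over $O[t]$, with a maximal ideal $\mathfrak n$ above $(\varpi,t)$;
* a finite free $R$-algebra $B$ with an $R$-linear $G$-action, such that $B/\mathfrak n^NB\cong A/(\varpi,t)^NA$ equivariantly.

For every model, the henselization of $R_{\mathfrak n}$ is the henselization $R^h$ of $O[t]_{(\varpi,t)}$.

In a chosen basis, a finite free algebra with $G$-action is described by its multiplication table, the coordinates of $1$, and the matrices of the elements of $G$. Call these its *structure constants*. The axioms are finitely many polynomial equations in them. By Artin approximation [Ar, Theorem 1.10], the structure constants of $A$ are congruent modulo $(\varpi,t)^N$ to a solution in $R^h$. So models exist.

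In a model, $B$ has a unique prime $x$ above $\mathfrak n$, and (∗) applies to $B_x=B\otimes_RR_{\mathfrak n}$. Let $\Sigma\subset\operatorname{Spec}R$ be the image of the non-smooth locus of $\operatorname{Spec}B\to S$. It is closed. Since $R^h$ is noetherian, we can choose a model for which the preimage $\Sigma^h\subset\operatorname{Spec}R^h$ is minimal.

We claim that $\Sigma$ contains no prime $\mathfrak q\subsetneq\mathfrak n$. This proves the theorem: after inverting an element of $R\setminus\mathfrak n$, we can take $\mathcal X=\operatorname{Spec}B$.

Suppose that such a prime $\mathfrak q$ exists. We construct a model with smaller $\Sigma^h$.

### Step 2. A deformation near $\mathfrak q$

By (∗), the ring $B_{\mathfrak q}=B\otimes_RR_{\mathfrak q}$ is regular, and $G$ acts freely on its spectrum. So $B_{\mathfrak q}$ is an étale $G$-torsor over $B_0=B_{\mathfrak q}^G$. The ring $B_0$ is regular, semilocal, and finite flat over $R_{\mathfrak q}$.

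Write $B_0=R_{\mathfrak q}[y_1,\dots,y_m]/\mathfrak a$ with $m\geq1$. Then $\mathfrak a/\mathfrak a^2$ is locally free of rank $m$, hence free. Lift a basis to $F_1,\dots,F_m\in\mathfrak a$. The ideal $\mathfrak a/(F)$ equals its square, so $B_0$ is a direct factor of $R_{\mathfrak q}[y]/(F)$.

Let $(w_j)$ be the list $1,t_1,\dots,t_d,y_1,\dots,y_m$, and introduce variables $\lambda=(\lambda_{ij})$. Let $H$ be the henselization of $R_{\mathfrak q}[\lambda]$ along the ideal $(\lambda)$. We use the standard lifting properties of henselian pairs [St].

By Zariski's main theorem and lifting of idempotents, $B_0$ lifts to a direct factor of
$$H[y]\big/\big(F_i-\textstyle\sum_j\lambda_{ij}w_j\big)_{1\le i\le m}$$
that is finite over $H$. This factor is flat, since it is a relative complete intersection of dimension $0$. The étale $G$-torsor $B_{\mathfrak q}$ lifts to it. The lifted torsor is a finite free $H$-algebra, with a basis lifting a given basis of $B$.

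Spreading out, we obtain:

* an element $h\in R\setminus\mathfrak q$ with $F_i\in R_h[y]$;
* an étale $R_h[\lambda]$-algebra $Q$ with $Q/(\lambda)=R_h$;
* a finite free $Q$-algebra $\tilde B$ with $G$-action, whose structure constants reduce modulo $(\lambda)$ to those of $B$, and which is étale over $Q[y]/(F_i-\sum_j\lambda_{ij}w_j)_i$.

Multiplying $h$ by a power of an element of $\mathfrak n\setminus\mathfrak q$, we may assume that $h\in\mathfrak n^N$.

### Step 3. Extending the deformation across $h=0$

We clear denominators by rescaling, as in Tougeron's form of the implicit function theorem. Write
$$Q=R_h[\lambda,z_1,\dots,z_r]/(\varphi_1,\dots,\varphi_r),$$
with $\det(\partial\varphi/\partial z)$ invertible in $Q$. Translate the $z_i$ so that they vanish in $Q/(\lambda)$. Multiply the vector $\varphi$ by the inverse of $\partial\varphi/\partial z$ at the origin. Then $\varphi_i-z_i\in(\lambda)+(z)^2$.

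For a large integer $c$, substitute $\lambda=h^{2c}\mu$ and $z=h^cz'$. Then
$$\varphi_i':=h^{-c}\varphi_i(h^{2c}\mu,h^cz')\in z_i'+hR[\mu,z'].$$
Let $Q'$ be the ring $R[\mu,z']/(\varphi')$ with $\det(\partial\varphi'/\partial z')$ inverted. It is étale over $R[\mu]$, and $Q'/hQ'=(R/h)[\mu]$. By flatness, $Q'\subset Q'_h$. The substitution defines a homomorphism $Q\to Q'_h$.

Each structure constant of $\tilde B$ is represented by a polynomial in $\lambda,z$ whose constant term is the corresponding structure constant of $B$. For $c$ large, its image therefore lies in $Q'$ and is congruent to that constant modulo $h^2$.

These images define a finite free $Q'$-algebra $B'$ with $G$-action. It satisfies $B'/h^2B'\cong B\otimes_RQ'/h^2Q'$ equivariantly. Moreover, $B'_h$ is étale over
$$R_h[\mu,y]\big/\big(F_i-h^{2c}\textstyle\sum_j\mu_{ij}w_j\big)_{1\le i\le m}.\tag{7}$$

### Step 4. A general member

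Let $\Omega$ be $k$ or an algebraic closure of $K$. The scheme $\operatorname{Spec}(R_h[y]\otimes_O\Omega)$ is empty or smooth of dimension $d+m$, with étale coordinates $t,y$.

At each of its $\Omega$-points, consider the map sending $\mu$ to the values and first derivatives of the $m$ equations in (7). This map is affine-linear and surjective. Vanishing of the values has codimension $m$. Failure of the $m\times(d+m)$ Jacobian matrix to have rank $m$ has codimension $d+1$.

The total codimension $m+d+1$ exceeds $d+m$. So for $\mu$ outside a proper closed subset, the Jacobian matrix has rank $m$ at every common zero.

The lifts to $O$ of a given tuple in $k$ are Zariski dense over $\overline K$. We can therefore choose a value of $\mu$, with entries in $O$, that avoids the bad subsets for both fields $\Omega$. For this value, (7) is smooth over $O$.

Specialize $Q'$ and $B'$ at this value. The specialization of $Q'$ is étale over $R$ and agrees with $R$ modulo $h^2$. Keep its connected component through the point above $\mathfrak n$. Since $h\in\mathfrak n^N$, we obtain a new model.

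The new model is smooth over $S$ where $h\neq0$. Both models are flat over $S$ with fibres of pure dimension $d$, so smoothness is tested by the tangent spaces of the geometric fibres. At a point where $h=0$, the tangent space depends only on the reduction modulo $h^2$, and these reductions agree.

Thus the new set $\Sigma^h$ is contained in the intersection of the old one with $\{h=0\}$. It omits the primes above $\mathfrak q$. This contradicts minimality and proves Theorem C. ∎

## 7. Proof of Theorem A

### Reduction to Theorem C's setting

Let $k_0=A/\mathfrak m$, and let $k$ be its algebraic closure. Put $n=\dim A$. If $n=0$, then $G$ is trivial, so assume $n\geq 1$.

If $A$ contains a field, put $W_0=k_0$ and $W=k$. Otherwise let $W_0$ be a Cohen ring of $k_0$, put $W=W(k)$, and choose a map $W_0\to W$ lifting $k_0\subset k$.

By (H), the image of $A^G$ in each $A/\mathfrak m^N$ is a local ring with nilpotent maximal ideal and residue field $k_0$. Formal smoothness of $W_0$ gives compatible maps to these rings. So we obtain a $G$-invariant coefficient map $W_0\to\hat A$.

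Replace $A$ by $\hat A\,\hat\otimes_{W_0}W$. Writing $\hat A$ as a quotient of $W_0[[x_1,\dots,x_n]]$ shows that the new ring is regular of dimension $n$, with residue field $k$. The ideals $I_\sigma$ are generated by the elements $\sigma x_i-x_i$, and their colengths are unchanged.

In mixed characteristic put $O=W(k)$. In equal characteristic put $O=k[[\varpi]]$, where $\varpi$ is a nonzero invariant element of $\mathfrak m$. In both cases $A$ is flat over $O$.

### The function $\mathrm{sw}_G$ is a virtual character over $\mathbf Q_\ell$

The case $n=1$ of the theorem is classical [Se2, §19], so let $n=d+1\ge2$. By Theorem C and (∗), we may compute the numbers $i(\sigma)$ on a $G$-scheme $\mathcal X$ as in Theorem B.

Then $\operatorname{dt}\Phi$ is a $\mathbf Q_\ell[G]$-module. By Theorem B, the virtual character
$$\chi=1+(-1)^d\operatorname{Tr}(\,\cdot\mid\operatorname{dt}\Phi)$$
takes the value $1-i(\sigma)=\mathrm{sw}_G(\sigma)$ at every $\sigma\ne1$. Hence $\mathrm{sw}_G-\chi=c\cdot r_G$ for some scalar $c$. Since $\langle\mathrm{sw}_G,1\rangle=0$, we get $c=-\langle\chi,1\rangle\in\mathbf Z$. So $\mathrm{sw}_G$ is the character of a virtual $\mathbf Q_\ell[G]$-module.

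### Projectivity and positivity

Suppose that $\ell$ divides the order of $\sigma$. Let $\tau$ be a power of $\sigma$ of order $\ell$. If $\tau$ fixed a nonzero vector of $\mathfrak m/\mathfrak m^2$, averaging would give a $\tau$-invariant regular parameter. Then $I_\tau$ would have $n-1$ generators, contradicting (H).

So $\tau-1$ is invertible on $\mathfrak m/\mathfrak m^2$. It follows that $\mathfrak m=I_\tau\subset I_\sigma$, and hence $\mathrm{sw}_G(\sigma)=0$.

A virtual $\mathbf Q_\ell$-character that vanishes on the elements of order divisible by $\ell$ comes from a virtual projective $\mathbf Z_\ell[G]$-module [Se2, §16.2]. Let $M$ be a simple $\mathbf F_\ell[G]$-module. The multiplicity of its projective envelope in this virtual module is a positive multiple of
$$\langle\mathrm{sw}_G,\operatorname{Tr}^{\rm Br}_M\rangle=\frac1{|G|}\sum_{\sigma}\big(i(\sigma)-1\big)\big(\dim M-\operatorname{Tr}^{\rm Br}_M(\sigma)\big).$$
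Here $\operatorname{Tr}^{\rm Br}_M$ is the Brauer character, and $\sigma$ runs over the nontrivial elements of order prime to $\ell$.

This number is rational. Under any complex embedding of the roots of unity, each term has nonnegative real part. So all the multiplicities are nonnegative, and $\mathrm{sw}_G$ is the character of a projective $\mathbf Z_\ell[G]$-module $\mathrm{Sw}_G$.

Finally, $a_G$ is the character of the direct sum of $\mathrm{Sw}_G\otimes\mathbf Q_\ell$ and the augmentation representation. This proves Theorem A. ∎

### Two consequences

**Corollary 6.** *Assume* (H) *and $p>0$.*

1. *Let $M$ be a finite-dimensional representation of $G$ over a finite field $\mathbf F$ of characteristic $\ell\ne p$. Then*
$$\dim_{\mathbf F}\operatorname{Hom}_G(\mathrm{Sw}_G,M)=\frac1{|G|}\sum_{\sigma\text{ of $p$-power order}}\mathrm{sw}_G(\sigma)\,\frac{p\dim M^\sigma-\dim M^{\sigma^p}}{p-1}.$$
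*In particular, the right side is a nonnegative integer. This Swan conductor depends only on the dimensions of the fixed spaces of elements of $p$-power order, and not on $\ell$.*

2. *If $\sigma\in G$ has order $p^r$, then $i(\sigma^{p^j})\equiv i(\sigma^{p^{j-1}})\pmod{p^j}$ for $1\le j<r$.*

*Proof.* For assertion 1, projectivity shows that the left side is $\langle\mathrm{sw}_G,\operatorname{Tr}^{\rm Br}_M\rangle$. The vanishing proved above holds for every prime $\ell\ne p$, so $\mathrm{sw}_G$ is supported on elements of $p$-power order. For such an element $\sigma$, the average of the Galois conjugates of $\operatorname{Tr}^{\rm Br}_M(\sigma)$ is
$$\frac{p\dim M^\sigma-\dim M^{\sigma^p}}{p-1},$$
by [Y, Lemma 1.1] or [SY, Lemma 4.1]. Averaging the inner product gives the formula.

For assertion 2, apply Theorem A to $\langle\sigma\rangle$, and put $i_j=i(\sigma^{p^j})$. The ideal $I_\tau$ depends only on the subgroup generated by $\tau$. For a character $\psi$ of order $p^m$, with $1\le m\le r$, direct summation therefore gives
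$$\langle a_{\langle\sigma\rangle},\psi\rangle=i_0+\sum_{j=1}^{m-1}\frac{i_j-i_{j-1}}{p^j}.$$
These numbers are all integers, which gives the congruences. ∎

In dimension 1, assertion 2 is the Hasse–Arf theorem for cyclic $p$-groups.
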